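# Two string rules, or one linear term rule, suffice for undecidability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that termination of string rewriting systems with two rules is undecidable, and that there is a monoid with two defining relations and undecidable word problem. The previous bounds were three rules (Matiyasevich and Sénizergues, 1996) and three relations (Matiyasevich, 1967). We also prove that termination of a single left- and right-linear term rewrite rule is undecidable, answering a question posed by Dauchet in 1991.

## 1. Introduction

Reduction orders such as the weighted path order of Yamada, Kusakari and Sakabe [1] aim to make termination proving automatic. No effective method can be complete for all finite systems [2]. How small must a system be before completeness becomes possible? The best known limits were the following.

* **Strings.** Matiyasevich and Sénizergues [4] proved that termination, termination of a given word, reachability and the common descendant problem are undecidable for three rules. This is still the record in [8] and [9, §5.2].
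* **Monoids.** Matiyasevich [3] constructed a three-relation monoid with undecidable word problem. No example with fewer relations was known [7].
* **Terms.** Dauchet [5] proved that termination of one left-linear rule is undecidable. His rule duplicates variables. Whether termination of one left- *and* right-linear rule is decidable is Problem 21 of the RTA list of open problems [6].

Fix the word $L=aa\,(aab)^4(abb)^4\,bb$. For $R\in\{a,b\}^*$ let
$$T(R)=\{\,aabb\to\varepsilon,\quad L\to R\,\}.$$

**Theorem A.** The set of words $R$ for which $T(R)$ terminates is $\Pi^0_2$-complete. There is also a fixed $R$ for which termination of a given word under $T(R)$ is undecidable.

**Theorem B.** There is a word $R$ such that the monoid $\langle a,b\mid aabb=1,\ L=R\rangle$ has undecidable word problem and $T(R)$ has undecidable common descendant problem. There is also a two-relation semigroup with undecidable word problem.

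**Theorem C.** Termination of a single term rewrite rule is $\Pi^0_2$-complete, even if every variable of the rule occurs exactly once on each side.

Thus, for string termination and for the word problem, only the case of one rule remains. Moreover, $\Pi^0_2$-complete sets are not recursively enumerable. So no sound method with finite, checkable certificates proves all terminating instances of either class. This covers every effective combination of path orders, interpretations and dependency pairs.

**Method.** As in Matiyasevich's construction, one long rule carries the program. The new point is that the single erasing rule $aabb\to\varepsilon$ can run it. Each copy of $R$ behaves as a cell that is eroded from both sides and so has a finite lifetime. Two neighbouring cells produce a new cell when their ages lie in prescribed sets. All data are stored in differences of ages. Sections 3–7 develop this reduction. Section 8 proves Theorem C independently.

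## 2. Conventions

A word *terminates* if it starts no infinite derivation, and a system terminates if all words do. A *redex* is an occurrence of a left-hand side. We use two elementary facts.

**(F1)** Suppose distinct redexes never overlap. Then two different steps from a word can be joined by one step each. Hence the system is confluent, and every reduct of a nonterminating word is nonterminating. In particular, a word with a normal form terminates.

**(F2)** A terminating word admits no infinite sequence of rewrite steps and deletions of a first or last letter. Indeed, the deleted letters could be kept as context.

When letters carry weights, the *height* of a position in a word is the weight of the prefix before it.

Turing machines are deterministic and have a two-way tape, and the head may stay in place. Configurations have finitely many nonblank cells. Besides the undecidability of the halting problem, we use one classical result: *the set of machines that halt from every configuration is $\Pi^0_2$-complete* [10, 11]. Termination of a finite rewrite system is a $\Pi^0_2$ property by König's lemma, so only hardness needs proof.

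## 3. Sliding systems

A *sliding system* is a finite alphabet $\Gamma$ with a map $\delta:\Gamma^2\to\Gamma^+$. It is a variant of a context-dependent Lindenmayer system, and acts by
$$F(x_1\cdots x_r)=\delta(x_1,x_2)\,\delta(x_2,x_3)\cdots\delta(x_{r-1},x_r),$$
with $F(w)=\varepsilon$ for $|w|\le1$. A word $w$ is *mortal* if $F^t(w)=\varepsilon$ for some $t$.

Let $M$ be a machine with states $Q$ and tape alphabet $\Sigma$. Take disjoint copies $\Sigma_l,\Sigma_r$ of $\Sigma$. Configurations are written as *full words*, the elements of
$${\vdash}\ \Sigma_l^*\,(Q\times\Sigma)\,\Sigma_r^*\ {\dashv}.$$
A letter of $Q\times\Sigma$ without a transition is *halting*. A word is *live* if it is a factor of a full word and has no halting letter. A word is live exactly when its factors of length at most 2 are live.

The *successor* of a live full word is obtained by inserting a blank cell next to each end marker and then performing one step of $M$. For a live word $z=z_1\cdots z_5$, let $\gamma(z)$ be the new content of the cell $z_3$, with two modifications. If $z_1={\vdash}$, prefix it with $\vdash$, the new content of the inserted cell, and the new content of $z_2$. If $z_5={\dashv}$, append the symmetric three letters.

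Let $\Gamma$ consist of a letter $\bot$ and letters $\langle z\rangle$ for live $z$ with $1\le|z|\le4$. Identify each live letter $z$ with $\langle z\rangle$, and each halting letter with $\bot$. For live $z=z_1\cdots z_{k+1}$ put
$$\delta(\langle z_1\cdots z_k\rangle,\langle z_2\cdots z_{k+1}\rangle)=\begin{cases}\langle z\rangle&1\le k\le3,\\ \gamma(z)&k=4.\end{cases}$$
All other values of $\delta$ are $\bot$. Then $F^4$ maps each live full word of length at least 5 to its successor.

**Lemma 1.** A live full word of length at least 5 is mortal iff $M$ halts from it. All words over $\Gamma$ are mortal iff $M$ halts from every configuration.

*Proof.* If $\delta(x,y)=\bot$, then $F^t(uxyv)\in F^t(ux)\,\bot^*\,F^t(yv)$ for $t\ge1$. Powers of $\bot$ are mortal. So, to prove a word mortal, we may split it between such letters $x,y$ and treat the pieces separately.

Let $w$ be a nonempty live word that is not full. It has at most one end marker, so $F^4(w)$ is a shorter factor of a full word and is not full. After splitting off a possible $\bot$, induction on length shows that $w$ is mortal. A full word with a halting letter splits into such words and $\bot$, so it is mortal too. This gives the first statement.

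An arbitrary word over $\Gamma$ splits into single letters and words $F^{k-1}(w)$ with $w$ live and $k\le4$. Live words of length at most 4 are mortal. The second statement follows. ∎

## 4. Birth systems

A *birth system* consists of an integer $n$, a set $E\subseteq\{1,\dots,n\}^2$, and sets $I,J\subseteq\{1,\dots,n\}$. A *row* is a finite sequence of cells, each with an *age* in $\{0,\dots,n-1\}$. One step does the following.

1. Increase every age by one.
2. For each pair of neighbours, now of ages $(i,j)$: if $(i,j)\notin E$, cut the row between them; if $(i,j)\in E\cap(I\times J)$, insert a *child* of age 0 between them.
3. Remove the cells of age $n$. We say that they *die*.

Rows separated by a cut evolve independently. A row is *mortal* if eventually no cells remain.

We now construct a birth system from a sliding system $(\Gamma,\delta)$. Births are triggered by a product set $I\times J$, so the construction must rule out unintended combinations of ages.

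### The construction

A *type* is a tuple $X=(e,x,y,k)$ with $e\in\{0,1\}$, $x,y\in\Gamma$ and $1\le k\le2|\delta(x,y)|$. Its *colour* is $e$. Its *letter* $\lambda(X)$ is the $\lceil k/2\rceil$-th letter of $\delta(x,y)$. The type is *odd* or *even* as $k$ is, *first* if $k=1$, and *last* if $k$ is maximal. If $X$ is not last, put $X^+=(e,x,y,k+1)$.

Assign distinct powers of 4, written $s_X$, to the types so that $s_X<s_{X^+}$. Put
$$S=\max_X s_X,\qquad P=10S,\qquad n=15S.$$
Uniqueness of base-4 expansions gives:

**(G)** A sum of at most three numbers $s_X$, taken modulo $P$, determines the multiset of types involved.

Call $(X,Z,Y)$, where $Z=(e,x,y,k)$, a *birth triple* if both of the following hold:

* $Y$ is odd, has colour $1-e$, and $\lambda(Y)=y$.
* Either $k=1$ and $X$ is even of colour $1-e$ with $\lambda(X)=x$, or $k>1$ and $Z=X^+$.

The types $X,Y$ determine $Z$. The *ages* of the triple are
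$$i=\begin{cases}P+s_Z-s_X&k=1,\\ s_Z-s_X&k>1,\end{cases}\qquad j=P+s_Z-s_Y.$$
Let $I$ and $J$ be the sets of all these $i$ and $j$, respectively. Their elements are at most $P+S$.

Let $E$ consist of the pairs $(i,j)\in\{1,\dots,n\}^2$ such that
$$i-j=\kappa P+s_Y-s_X$$
for some $X,Y,\kappa$ satisfying one line of this table.

| Line | Types | $\kappa$ | Restriction |
|---|---|---|---|
| 1 | $X$ odd, $Y=X^+$ | 0 | none |
| 2 | $X$ even, $Y$ odd, same colour | 0 | $j\le P+s_Z-s_Y$, where $(X,Z,Y)$ is the birth triple |
| 3 | $X$ even, $Y$ first, different colours | 1 | none |
| 4 | $(X,X^+,Y)$ is a birth triple | −1 | $i\le s_{X^+}-s_X$ |
| 5 | $X$ last, $Y$ odd, different colours | −1 | none |
| 6 | $X$ last, $Y$ even, different colours | −1 | $i>S$ |

In every line $X\ne Y$. By (G), the residue of $i-j$ modulo $P$ therefore determines $(X,Y)$. We call $(X,Y)$ the *label* of $(i,j)$.

**Lemma 2.** The set $E\cap(I\times J)$ consists exactly of the ages of birth triples. Thus births occur exactly in lines 2 and 4, when the restriction holds with equality.

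*Proof.* The ages of a triple clearly lie in this set. Conversely, let $(i,j)$ lie in it and have label $(X,Y)$. Let $i$ come from a triple $(X_1,Z_1,\cdot)$ and $j$ from a triple $(\cdot,Z_2,Y_2)$. By (G),
$$\{Y,X_1,Z_2\}=\{X,Z_1,Y_2\}$$
as multisets. Since $Y_2\ne Z_2$, either $Y_2=Y$ or $Y_2=X_1$.

Suppose $Y_2=Y$. Since $X_1\ne Z_1$, we get $X_1=X$ and $Z_1=Z_2$. The conditions defining a triple constrain $(X,Z)$ and $(Z,Y)$ separately. So $(X,Z_1,Y)$ is a triple, and its ages are $(i,j)$.

Suppose $Y_2=X_1$. Since $X\ne Y$, we get $Y=Z_1$ and $X=Z_2$. As $X_1=Y_2$ is odd, we have $Y=Z_1=X_1^+$ and $i\le S$. Thus $Y$ is even and has the colour of $Y_2$, which differs from that of $X=Z_2$. Only line 6 permits this, and it requires $i>S$, a contradiction. ∎

### Simulation

A *standard row* has cells of types $X_1,X_1^+,\dots,X_r,X_r^+$, where the $X_h$ are odd and of one colour $e$, and a cell of type $X$ has age $P-s_X$. It *represents* the word $\lambda(X_1)\cdots\lambda(X_r)$.

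**Lemma 3.** A standard row representing $w=x_1\cdots x_r$ evolves in $P$ steps, without cuts, into a standard row representing $F(w)$. The new types are $(1-e,x_h,x_{h+1},k)$, ordered by $h$ and then by $k$.

*Proof.* At time $t$, an original cell of type $X$ has age $P-s_X+t$. We follow all neighbouring pairs, using Lemma 2 to locate the births.

The pair $(X_h,X_h^+)$ is in line 1. The pair $(X_h^+,X_{h+1})$ is in line 2 until time $s_Z$, when the child $Z=(1-e,x_h,x_{h+1},1)$ is born. Afterwards $(X_h^+,Z)$ is in line 3, and $(Z,X_{h+1})$ is in line 4 until $Z^+$ is born at time $s_{Z^+}$. The remaining siblings are born in the same way, all by time $S$. The last one forms a pair in line 5 with $X_{h+1}$. Consecutive siblings form pairs in lines 1 and 2.

An original cell $X$ dies at time $5S+s_X\le6S$. So $X_{h+1}$ dies before $X_{h+1}^+$. In between, the last sibling and $X_{h+1}^+$ form a pair in line 6, whose left age exceeds $4S$. After both deaths, the last sibling forms a pair in line 2 with the first child of the next family, if there is one.

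Up to time $P$, a new cell $Y$ has age at most $P-s_Y$. So pairs of new cells in line 2 satisfy their restriction strictly and have no child. At time $P$ the row is as stated. ∎

Termination concerns all starting words, so we must also control nonstandard rows.

**Lemma 4.** All rows are mortal iff all words over $\Gamma$ are mortal.

*Proof.* If $w$ is immortal, then $F(w)$ is represented by a standard row, which is immortal by Lemma 3.

Conversely, follow an immortal row. Call a pair of neighbours *valid* if it will not be cut in the next step. A valid pair has a label. Cutting invalid pairs in advance does not change the evolution.

By Lemma 2, each birth corresponds to a triple $(X,Z,Y)$. Give the child the type $Z$. We claim that *the label of any valid pair containing a typed cell assigns that cell its type.*

A persisting pair keeps its age difference, and hence its label while it is valid. A birth replaces a pair labelled $(X,Y)$ by two pairs whose labels, if they are valid, are $(X,Z)$ and $(Z,Y)$. Parents do not die in the step of a birth, since $P+S<n$.

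It remains to consider a pair created by a death. Since $(n,n)\notin E$, it arises from a single dying cell between pairs $(i,n),(n,j)\in E$. Let their labels be $(X,Y)$ and $(Y',Z)$. Lines 2 and 4 allow only ages at most $P+2S<n$. Hence the left pair is in line 5 or 6, so $X$ is last and $i>4S$. The right pair is in line 1 or 3.

Suppose the new pair is valid, with label $(A,B)$. Adding the two age differences and using (G) gives
$$\{Y,Z,A\}=\{X,Y',B\}.$$
If $Y=Y'$, then $(A,B)=(X,Z)$, as required. Otherwise $Y=B$, and then $Z=X$ and $A=Y'$. In that case $Z$ is even, so the right pair is in line 1. Thus $A$ is odd and has the colour of $X$, which differs from that of $B=Y$. Only line 4 permits such a label. It requires $i+1\le S$, a contradiction. This proves the claim.

After $n$ steps all initial cells have died, so all cells are typed. Cut the invalid pairs and choose an immortal row. By the claim, the value $\text{age}+s_{\text{type}}$ modulo $P$ is the same for all its cells. This value increases by one at each step and is shared by newborn cells. Wait until it is 0, cut the invalid pairs, and again choose an immortal row.

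Since ages are below $15S$, each cell of type $X$ now has age $P-s_X$. Hence every pair is in line 1 or 2. The row is therefore a standard row, possibly lacking its first or last cell. In a standard row those two cells have no children and stay at the ends until they die, so restoring them does not affect the other cells. We obtain an immortal standard row. By Lemma 3 it represents an immortal word. ∎

## 5. From birth systems to four rules

Given a birth system, we define a word $R$ over $\{p_0,p_1,q_0,q_1\}$ and consider the system
$$T_4:\qquad p_0q_0\to\varepsilon,\quad p_0q_1\to\varepsilon,\quad p_1q_0\to\varepsilon,\quad p_0p_1p_1q_1q_1q_0\to R.$$
Its redexes never overlap, so (F1) applies.

Call a factor $p_0p_1q_1q_0$ a *wall*. No redex meets a wall, a leading run of $q$'s, or a trailing run of $p$'s. For questions of termination we may therefore cut at walls and discard such runs.

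Put $m=2n+4$. For $i,j\in\{1,\dots,n\}$ define bit strings of length $m$:
$$\alpha(i)=0\alpha_1\,0\alpha_2\cdots0\alpha_n\,0\,\xi\,\xi\,0,\qquad \beta(j)=0\beta_1\,0\beta_2\cdots0\beta_n\,0\,\eta\,\eta\,0.$$
Here $\alpha_k=1$ iff $k=i$, and $\beta_k=1$ iff $(k,j)\notin E$. Also $\xi=1$ iff $i\in I$, and $\eta=1$ iff $j\in J$.

The *block* $U_i$ is the word of $p$'s whose subscripts spell $\alpha(i)$ backwards. The *block* $D_j$ is the word of $q$'s whose subscripts spell $\beta(j)$. Cancelling from the middle gives
$$U_iD_j\ \to^*\ \begin{cases}p\cdots p\,(\text{wall})\,q\cdots q&(i,j)\notin E,\\ R&(i,j)\in E\cap(I\times J),\\ \varepsilon&\text{otherwise.}\end{cases}\tag{1}$$
Define
$$V_i=D_{i+1}\cdots D_n\,U_n\cdots U_{i+1}\quad(0\le i\le n),\qquad R=V_0.$$
Thus $V_{i-1}=D_iV_iU_i$ and $V_n=\varepsilon$. For a row $\rho$ with ages $i_1,\dots,i_r$, put $\operatorname{code}(\rho)=V_{i_1}\cdots V_{i_r}$.

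**Lemma 5.** The word $\operatorname{code}(\rho)$ terminates iff $\rho$ is mortal. If all rows are mortal, then every product of blocks terminates.

*Proof.* Give $U$-blocks weight $1$ and $D$-blocks weight $-1$. In a product of blocks, each block touching the maximal height is an initial $D$-block, a final $U$-block, or part of a factor $U_iD_j$ peaking at that height. A *round* discards the first two kinds. According to (1), it replaces each of these factors by $R$ or $\varepsilon$, or removes it and cuts the word there. By (F1), a word terminates iff all the resulting pieces do.

On $\operatorname{code}(\rho)$, a round is exactly one step of the birth system. If $\rho$ is mortal, nothing remains after finitely many rounds. Otherwise there are infinitely many births, which give an infinite derivation.

In an arbitrary product of blocks, each round lowers the maximal height by one, so the original blocks eventually disappear. Each inserted copy of $R$ loses its first and last block in every later round. Hence the remaining pieces are eventually codes of rows. ∎

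**Lemma 6.** $T_4$ terminates iff all rows are mortal.

*Proof.* By Lemma 5, it suffices to extract a nonterminating product of blocks from an infinite derivation.

Write $U=U_n\cdots U_1$ and $D=D_1\cdots D_n$, so that $R=DU$. A *part* is a nonempty prefix of $U$ or a nonempty suffix of $D$. Every redex consists of $p$'s followed by $q$'s. Hence what survives of an inserted copy of $U$ is always a prefix, and what survives of a copy of $D$ is always a suffix.

Eventually the derivation consumes no more letters of its starting word. One of the finitely many factors delimited by the surviving original letters then undergoes infinitely many steps. So we may assume that every word in the derivation is a product of parts, with the decomposition inherited from step to step.

Give the $p$'s weight $1$ and the $q$'s weight $-1$. Rewriting preserves the heights of surviving letters. The *phase* of a part is the height of its lower end modulo $m$. A *zone* is a maximal sequence of consecutive parts of equal phase.

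Consider an application of the long rule. Every nonempty prefix of $U$ begins with $p_0$, so the factor $p_0p_1p_1$ of the redex lies in one part. In $U$, this factor occurs only at the start of a block. The phase of that part is therefore the height of the start of the redex, modulo $m$. The same holds for the part containing $q_1q_1q_0$, and for the two new parts.

Thus the long rule acts inside a zone, and no step increases the number of zones. Eventually this number is constant. From then on, each step either acts inside a zone or deletes an end letter from two adjacent zones. By (F2), some zone is nonterminating.

In this zone, the block boundaries are exactly the positions whose height is congruent to its phase. So an incomplete block either consists of leading $q$'s or trailing $p$'s, which we discard, or belongs to a pair formed by a prefix of some $U_i$ and an equally long suffix of some $D_j$. As in (1), such a pair reduces to $\varepsilon$, to $R$, or to $p\cdots p\,(\text{wall})\,q\cdots q$. Reduce these pairs, cut at the walls, and discard the leftover letters. The pieces are products of blocks, and by (F1) one of them is nonterminating. ∎

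## 6. From four rules to two

Put $c=aab$ and $d=abb$, and read the four letters as words over $\{a,b\}$:
$$p_0=aa,\qquad p_1=cc,\qquad q_0=bb,\qquad q_1=dd.$$
Then $L=p_0p_1p_1q_1q_1q_0$, and $R$ becomes a word over $\{a,b\}$. The erasing rule performs all three cancellations of $T_4$:
$$p_0q_0=aabb\to\varepsilon,\qquad p_0q_1=a(aabb)abb\to^2\varepsilon,\qquad p_1q_0=aab(aabb)b\to^2\varepsilon.$$
In contrast, $p_1q_1$ is irreducible.

Give $a$ weight $1$ and $b$ weight $-1$. Both $aabb$ and $L$ have weight 0, and their nonempty proper prefixes have positive weight. Their nonempty proper suffixes therefore have negative weight. Also, $L$ does not contain $aabb$. So distinct redexes of $T(R)$ never overlap, and (F1) applies.

**Lemma 7.** A word over $\{p_0,p_1,q_0,q_1\}$ terminates under $T_4$ iff it terminates under $T(R)$. Moreover, $T_4$ terminates iff $T(R)$ does.

*Proof.* Each $T_4$-step is simulated by one or two $T(R)$-steps. This gives one direction of both statements.

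For the other direction, write words over $\{a,b\}$ as sequences of *tokens*. The tokens are $p_0,p_1,q_0,q_1$ and the *singles* $[a],[b],[c],[d]$, which spell $a,b,c,d$. We allow three kinds of *moves*.

1. The rules of $T_4$.
2. $[a]q_i\Rightarrow[d]$ for $i=0,1$; $\ p_0[d]\Rightarrow[a]$; $\ p_0[a]\Rightarrow[a]p_0$; and their mirror images.
3. $[a][d]\Rightarrow\varepsilon$; $\ [a][a]\Rightarrow p_0$; $\ [c][c]\Rightarrow p_1$; $\ [c]p_1[c]\Rightarrow p_1p_1$; and their mirror images.

The mirror image reverses the order and exchanges $a\leftrightarrow b$, $c\leftrightarrow d$ and $p_i\leftrightarrow q_i$. Each move performs zero or more $T(R)$-steps on the word spelled.

*Claim 1: if $T_4$ terminates, then so do the moves.*

Moves of kind 3 lower the number of singles and the other moves preserve it. So consider an infinite sequence of moves of kinds 1 and 2. The singles divide the token sequence into a fixed number of segments, possibly empty. Each single stays within $\{[a],[d]\}$ or within $\{[b],[c]\}$. Tokens cross singles of the first class only rightwards, and singles of the second class only leftwards.

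Some segment changes infinitely often. By (F2), it must receive infinitely many tokens from a neighbour, say the left one. That neighbour also changes infinitely often and receives nothing from its right. So it receives infinitely many tokens from its left. Continuing to the first segment gives a contradiction.

*Claim 2: a token sequence admitting no move spells an irreducible word.*

Split the tokens into *units* $a,b,c,d$. The absence of moves has these consequences:

* A unit $a$ is never followed by a unit $d$.
* Adjacent units $a,b$ must be the singles $[a][b]$.
* A single $[a]$ is never preceded by a unit $a$.

The only unit ending in the letter $a$ is $a$ itself. Hence every occurrence of $aab$ is a unit $c$. Symmetrically, every occurrence of $abb$ is a unit $d$. Since units do not overlap, $aabb$ does not occur.

An occurrence of $L$ must consist of the units $aa\,cccc\,dddd\,bb$. Its $aa$ is a token $p_0$ by the third consequence above. Its $cccc$ is $p_1p_1$, since no move of kind 3 applies. The second half is symmetric. So a move of kind 1 applies, a contradiction.

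If $T_4$ terminates, the two claims give every word a $T(R)$-normal form, and (F1) gives termination. For an individual $T_4$-terminating word, apply Claim 2 to its $T_4$-normal form. ∎

## 7. Proofs of Theorems A and B

### Theorem A

The word $R$ is computable from $M$. By Lemmas 1, 4, 6 and 7, $T(R)$ terminates iff $M$ halts from every configuration. This proves $\Pi^0_2$-hardness.

For $w=x_1\cdots x_r\in\Gamma^*$, let $\rho(w)$ be the standard row with types $(0,x_h,x_{h+1},k)$. It represents $F(w)$. Let $w$ be a live full word of length at least 5. By Lemmas 1, 3, 5 and 7, $\operatorname{code}(\rho(w))$ terminates iff $M$ halts from $w$. Fixing a machine with undecidable halting problem proves the second statement. ∎

### Theorem B

Fix an undecidable recursively enumerable set $K$. Choose a machine $M$ with all transitions defined and with an *idle* state, in which it never writes, moves or changes state. On input $k\in K$, it eventually erases its tape, returns to its starting cell and becomes idle. On other inputs it never becomes idle. Construct $F$ and $R$ from $M$.

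Given $k$, let $u$ be the full word of its initial configuration, padded with four further blanks at each end. Let $v$ be the full word of the same length with a blank tape and an idle head in the same position. Then
$$k\in K\iff F^g(u)=F^g(v)\text{ for some }g.\tag{2}$$
Every iterated successor of $u$ or $v$ has four blanks next to each end marker. Hence, for every $g$, the words $F^g(u)$ and $F^g(v)$ agree in their first two letters and in their last two letters.

Let $\rho_t$ and $\rho'_t$ be the rows obtained after $t$ steps from $\rho(u)$ and $\rho(v)$. No cuts occur. In the evolution described in Lemma 3, the age of the leftmost cell at each time depends only on the first two letters of the words $F^g(u)$, respectively $F^g(v)$. The same holds for the rightmost cell and the last two letters. So these ages agree in $\rho_t$ and $\rho'_t$.

Perform $t$ rounds, this time keeping the outer blocks. We obtain
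$$\operatorname{code}(\rho_0)\to^*G_t\operatorname{code}(\rho_t)H_t,\qquad \operatorname{code}(\rho'_0)\to^*G_t\operatorname{code}(\rho'_t)H_t,\tag{3}$$
with the same product $G_t$ of $t$ $D$-blocks and the same product $H_t$ of $t$ $U$-blocks.

We claim that $\operatorname{code}(\rho_0)$ and $\operatorname{code}(\rho'_0)$ have a common descendant under $T(R)$ iff $k\in K$.

If $k\in K$, then (2) and Lemma 3 give $\rho_{gP}=\rho'_{gP}$ for some $g$. So (3) gives a common descendant.

Conversely, suppose there is a common descendant. Use the weights of Section 6, and call the height at the start of a redex its *level*. Choose a multiple $t$ of $P$ so large that both joining derivations use only redexes of level at least $-2mt$. Rewriting restricted to such redexes is confluent, because redexes are disjoint and steps preserve heights.

The derivations (3) obey this restriction. Their results are normal forms for it, as we now check. All interior positions of a permitted redex have height above $-2mt$, whereas all positions of the middle factor in (3) have height at most $-2mt$. So a permitted redex would lie within $G_t$ or $H_t$. But every redex contains both $aa$ and $bb$, while $G_t$ contains no $aa$ and $H_t$ contains no $bb$.

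The two results in (3) are therefore equal, and $\operatorname{code}(\rho_t)=\operatorname{code}(\rho'_t)$. A code returns to its initial height exactly at the ends of its factors $V_i$, whose lengths determine the ages. In a standard row the ages determine the types, and hence the word represented. Thus $F^{t/P+1}(u)=F^{t/P+1}(v)$, and $k\in K$ by (2).

This proves the claim. Since $T(R)$ is confluent, two words have a common descendant iff they are equal in the monoid. Both problems are therefore undecidable.

For the semigroup, add a letter $e$ and encode $z_1\cdots z_r$ as $ez_1ez_2\cdots ez_re$, so that $\varepsilon$ becomes $e$. Encode both relations in this way. All their sides are nonempty. Their applications to encoded words, in either direction, correspond exactly to applications of the original relations. ∎

## 8. One linear term rule

Like Dauchet [5], we put all transitions of a machine side by side in one rule. We cannot copy a configuration to offer it to all transitions at once. Instead, it travels around a ring of *gates*, each of which can apply one transition. The gates and the ring are both operated by the same rule.

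Use the standard encoding of configurations as terms $q(s,t)$, with unary tape symbols and a constant $\triangleright$ for the blank remainder of the tape (see [11]). The machine becomes a set of rules $u_i\to v_i$ for $1\le i\le m$, such as $q(x,\sigma(y))\to q'(\sigma'(x),y)$. In each rule, every variable occurs once on each side. We may assume that $m\ge2$ and that different rules have disjoint variables.

Write $s\rightsquigarrow s'$ for a step with one of these rules at the root. An infinite $\rightsquigarrow$-sequence exists iff the machine fails to halt from some configuration. This remains true over a larger signature, because foreign subterms are never inspected and can be replaced by $\triangleright$.

Take new symbols $f,g,h,\mathsf{on},\mathsf{off}$ and a new constant $0$, where $f$ has arity $m+1$. For $i\le m$, let $W_i(t)$ be the $f$-term with $t$ as its $i$-th argument and fresh variables elsewhere. Let $\bar z$ list all these fresh variables. With further variables $y_1,\dots,y_m$, define
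$$l=f\Big(\mathsf{off}(u_1),\dots,\mathsf{off}(u_m),\ h\big(W_1(y_1),\dots,W_{m-1}(y_{m-1}),W_m(\mathsf{on}(y_m))\big)\Big).$$
For $i\le m+1$, obtain $K_i(t)$ from $l$ by replacing all variables by $0$ and then replacing the $i$-th argument by $t$. The terms $K_i(t)$ with $i\le m$ are the *gates*. Put
$$N(t_1,\dots,t_m)=K_{m+1}\big(h(K_1(t_1),\dots,K_m(t_m))\big),$$
$$N_0=N(\mathsf{off}(y_m),y_1,\dots,y_{m-1}),\qquad r=f\big(\mathsf{on}(v_1),\dots,\mathsf{on}(v_m),\ g(N_0,\bar z)\big).$$
Every variable occurs exactly once in $l$ and exactly once in $r$. Theorem C follows from the next lemma.

**Lemma 8.** The rule $l\to r$ terminates iff there is no infinite $\rightsquigarrow$-sequence.

*Proof.* Let $\Omega$ be the set of terms that start infinite $\rightsquigarrow$-sequences, and suppose it is nonempty. For each $s\in\Omega$ choose a step $s\rightsquigarrow s'$ with $s'\in\Omega$, and let $\iota(s)$ be the index of its rule. Call $(t_1,\dots,t_m)$ *good* if each $t_i$ is either $\mathsf{on}(s)$ with $s\in\Omega$, or $\mathsf{off}(s)$ with $s\in\Omega$ and $\iota(s)\ge i$. Good tuples exist.

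Take a good tuple and consider $N(t_1,\dots,t_m)$. Each gate $K_i(\mathsf{off}(s))$ with $\iota(s)=i$ is a redex. Contracting it gives an $f$-term with $i$-th argument $\mathsf{on}(s')$. After contracting all these gates, let $t'_i$ be the $i$-th argument of the $i$-th term below $h$. Necessarily $t'_m=\mathsf{on}(s)$ for some $s\in\Omega$. The whole term is now a redex, and its reduct contains
$$N(\mathsf{off}(s),t'_1,\dots,t'_{m-1}).$$
This tuple is again good. Repeating gives an infinite derivation.

Conversely, suppose $l\to r$ does not terminate. We use the minimal-term argument underlying dependency pairs [12]. A nonterminating term whose proper subterms terminate rewrites below the root to some $l\sigma$, where $r\sigma$ is nonterminating and all values of $\sigma$ terminate. A minimal nonterminating subterm of $r\sigma$ then has the form $w\sigma$, where $w$ is an $f$-rooted subterm of $r$. Iterating gives such subterms $w_k$ and substitutions $\sigma_k$ with
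$$w_k\sigma_k\to^*l\sigma_{k+1}\quad\text{by steps below the root, for all }k\ge0.\tag{4}$$

Rewriting never changes the root symbol of a term. So the last argument of $w_k$ has root $h$, and $w_k$ is either $N_0$ or one of its gates.

Suppose $w_k$ is a gate. Its last argument is ground and irreducible, so $y_j\sigma_{k+1}=0$ for all $j$. The gates of $N_0\sigma_{k+1}$ are then $K_1(\mathsf{off}(0))$ and $K_j(0)$ for $j\ge2$. They are irreducible. So is $N_0\sigma_{k+1}$, because $K_m(0)$ does not match $W_m(\mathsf{on}(y_m))$. This contradicts (4) for $k+1$. Hence $w_k=N_0$ for all $k$.

Let $\widehat t$ be obtained from $t$ by replacing all maximal $f$-rooted subterms by $0$. It is invariant under rewriting of $t$. An $f$-rooted term can undergo at most one root step, since afterwards its last argument has root $g$. So, for $i\le m$, a derivation from an $f$-rooted term with $i$-th argument $t$ either leaves $\widehat t$ unchanged, or changes it from $\mathsf{off}(s)$ to $\mathsf{on}(s')$ with $s\rightsquigarrow s'$.

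Apply this to gates $1,2,\dots,m$ in $m$ successive instances of (4). In the sequence
$$\mathsf{off}(\widehat{y_m\sigma_k}),\quad\widehat{y_1\sigma_{k+1}},\quad\dots,\quad\widehat{y_{m-1}\sigma_{k+m-1}},\quad\mathsf{on}(\widehat{y_m\sigma_{k+m}}),$$
each term equals its predecessor or results from it by such a change. The sequence starts with $\mathsf{off}$ and ends with $\mathsf{on}$, so exactly one change occurs. Therefore
$$\widehat{y_m\sigma_k}\rightsquigarrow\widehat{y_m\sigma_{k+m}}$$
for every $k$. This gives an infinite $\rightsquigarrow$-sequence. ∎

## 9. What remains open

Theorem C answers the main question of RTA Problem 21. It does not settle the special case of one *string* rule mentioned there. That case and the word problem for one-relation monoids remain open. Of the four problems shown undecidable for three rules in [4], we have brought three down to two rules. Our construction does not do so for reachability.
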